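\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The degenerate Monge-Amp\`ere equation with smooth data]{On the optimal H\"older exponent for the degenerate Monge-Amp\`ere equation with smooth data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the interior regularity of convex solutions to $\det D^{2}u=f$ in dimension $n$, when $f$ is smooth and nonnegative and nothing is assumed about its roots or its zero set. Let $\gamma_{n}$ be the supremum of the exponents $\gamma$ for which all solutions with zero boundary values are locally $C^{1,\gamma}$. We prove that
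\[
\frac{1}{\gamma_{n}}=\log n+O(\log\log n).
\]
The regularity estimate holds for every $n\geq3$, needs only $f\in C^{2n}$, and applies to the degenerate Minkowski problem. The examples that show its sharpness have polynomial right-hand sides and are smooth away from one point.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the interior regularity of convex solutions to
\begin{equation}\label{MA}
\begin{cases}
\det D^{2}u=f\geq0\quad\text{in}\ \Omega,\\
u=0\quad\text{on}\ \partial\Omega,
\end{cases}
\end{equation}
where $\Omega\subset\mathbb{R}^{n}$ is a bounded convex domain and $n\geq3$. Solutions are understood in the sense of Alexandrov: the subgradient image of each Borel set $E\subset\Omega$ has measure $\int_{E}f$. For bounded $f$ there is exactly one convex solution in $C(\overline{\Omega})$; see \cite{Figalli}.

If $f$ is smooth and positive, then $u$ is smooth in $\Omega$ by the work of Pogorelov \cite{Pogorelov}. If $f$ is allowed to vanish, the known second-order estimates in general dimension require a root of $f$ to be regular. On smooth uniformly convex domains, Guan \cite{Guan} obtained $C^{1,1}$ solutions under the condition $f^{1/(n-1)}\in C^{1,1}$, and Guan-Trudinger-Wang \cite{GTW} extended this to general boundary values. B{\l}ocki \cite{Blocki} proved the corresponding interior result on arbitrary bounded convex domains. Lyu \cite{Lyu} obtained global $C^{1,1}$ solutions when $f\geq0$ and $f^{3/(2n-2)}\in C^{2,1}$ on a larger domain. Neither exponent can be improved, by an example of Wang \cite{Wang} whose right-hand side has the form
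\[
|x'|^{\beta}\,\eta\big(x_{1}/|x'|^{\alpha}\big),\qquad \eta\in C_{c}^{\infty}(\mathbb{R}),
\]
and is only finitely differentiable.

Even $f=x_{1}^{2}$ violates both root conditions. As noted in \cite{GTW}, geometric applications call for results that assume only the smoothness of $f$. In dimension three, Guan \cite{Guan} showed that $0\leq f\in C^{3,1}(\mathbb{R}^{3})$ suffices for $C^{1,1}$ regularity. In general dimension, Caffarelli \cite{Caffarelli} proved interior $C^{1,\gamma}$ regularity when $f\,dx$ is a doubling measure; see Caffarelli-Tang-Wang \cite{CTW} for the global theory. That exponent depends on the doubling constant, however, and a smooth nonnegative function need not be doubling.

It thus remains to determine how much regularity follows from the smoothness of $f$ alone. We measure this by
\[
\gamma_{n}:=\sup\big\{\gamma\in(0,1]:\ u\in C^{1,\gamma}_{\rm loc}(\Omega)\ \text{for all $\Omega$ and all}\ 0\leq f\in C^{\infty}(\overline{\Omega})\big\}.
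\]
Our first result is a lower bound in every dimension.

\begin{theorem}\label{thmA}
Let $n\geq3$ and
\begin{equation}\label{gam}
\gamma=\frac{1}{\log n+3\log\log n+21}.
\end{equation}
Let $0\leq f\in C^{2n}(\overline{\Omega})$, and let $u$ be the solution of \eqref{MA}. Then $u\in C^{1,\gamma}_{\rm loc}(\Omega)$, and for every $\delta>0$,
\[
|Du(x)-Du(y)|\leq C|x-y|^{\gamma},\quad\forall x,y\in\{u<-\delta\},
\]
where $C$ depends only on $n$, $\delta$, $\operatorname{diam}\Omega$ and $\|f\|_{C^{2n}(\overline{\Omega})}$.
\end{theorem}

\begin{corollary}\label{corA}
Let $n\geq3$ and let $\gamma$ be given by \eqref{gam}.

$(\mathrm{i})$ Every strictly convex solution of $\det D^{2}u=f$ in an open convex set, with $0\leq f\in C^{2n}$, is locally $C^{1,\gamma}$.

$(\mathrm{ii})$ If a convex body in $\mathbb{R}^{n+1}$ with nonempty interior has a surface area measure with density $0\leq f\in C^{2n}(\mathbb{S}^{n})$, then its support function belongs to $C^{1,\gamma}(\mathbb{S}^{n})$.
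\end{corollary}

Our second result shows that the logarithm in \eqref{gam} is necessary, together with its coefficient, even for polynomial data.

\begin{theorem}\label{thmB}
There is $n_{0}$ with the following property. Let $n\geq n_{0}$ and let $\gamma$ be a rational number with
\begin{equation}\label{range}
\frac{1}{\log n-7\log\log n}\leq\gamma\leq\frac{1}{20}.
\end{equation}
Then there exist a nonnegative polynomial $f$ and a convex solution $u$ of $\det D^{2}u=f$ in $\mathbb{R}^{n}$ such that $u\in C^{\infty}(\mathbb{R}^{n}\setminus\{0\})$, $u(x)\to\infty$ as $|x|\to\infty$, and
\[
u(x_{1},0)=c_{0}|x_{1}|^{1+\gamma}\quad\text{for some}\ c_{0}>0.
\]
\end{theorem}

The function $u-1$ solves \eqref{MA} in the smooth bounded convex domain $\{u<1\}$, and its gradient has no H\"older exponent larger than $\gamma$ at the origin. The two theorems therefore give the following.

\begin{corollary}\label{corB}
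For all large $n$,
\[
\log n-7\log\log n\leq\frac{1}{\gamma_{n}}\leq\log n+3\log\log n+21.
\]
In particular, $\gamma_{n}\log n\to1$. The same bounds hold if only polynomials $f$ are admitted in the definition of $\gamma_{n}$.
\end{corollary}

\begin{remark}[On the scope of the results]
Restricted to a ball centered at the origin, the solution in Theorem \ref{thmB} has smooth boundary values. Hence in high dimensions the root condition in \cite{GTW} cannot be replaced by real analyticity, even if one asks only for $C^{1,\gamma}$ regularity with a dimension-free $\gamma$. We do not determine the exact value of $\gamma_{n}$ for an individual $n\geq4$, and we do not study regularity up to the boundary.
\end{remark}

The proof of Theorem \ref{thmA} compares $u$ with an average of its translates along a line. The use of translates together with concavity is classical; see Bedford-Taylor \cite{BT}. Our cutoff follows Pogorelov \cite{Pogorelov} and B{\l}ocki \cite{Blocki}. As in \cite{Guan} and \cite[Lemma 2.1]{Lyu}, the degeneracy is handled by a one-sided inequality on lines that comes from the Taylor expansion of $f$. Here the inequality is nonlocal: it bounds $\log f$ by its average against a Cauchy measure truncated at $T$, with an error of about $n/T$. This error is beaten by a gain in Jensen's inequality, which is available when $\gamma\log T$ is slightly less than $1$. Taking $T$ slightly larger than $n$ leads to \eqref{gam}.

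For Theorem \ref{thmB} we use the scaling of Wang's example with a polynomial in place of $\eta$, and we find a homogeneous solution by shooting. Homogeneous solutions in the plane were studied through an ordinary differential equation by Daskalopoulos-Savin \cite{DS}. Our polynomial is the square of an approximation to the Fourier transform of the Kaiser window \cite{KS}. The logarithm enters through polynomial approximation with the weight $e^{-|y|}$, whose logarithmic rate is classical \cite{FGR}.

Section 2 contains two one-dimensional inequalities. Section 3 proves Theorem \ref{thmA} and Corollary \ref{corA}. Section 4 reduces Theorem \ref{thmB} to the global solvability of an ordinary differential equation, and Section 5 constructs a polynomial for which a global solution exists. Sections 4 and 5 are independent of Sections 2 and 3 and reuse some letters.

\medskip
\noindent\textbf{Notation.}

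\noindent 1. $x=(x_{1},x')\in\mathbb{R}\times\mathbb{R}^{n-1}$.

\noindent 2. $\mathbf{I}$ is the identity matrix, and $A(\xi,y)=\xi^{T}Ay$ for a symmetric matrix $A$.

\noindent 3. $q=1+\gamma$, and $\log$ is the natural logarithm.

\section{Preliminaries}

In Sections 2 and 3 we fix
\[
L:=\log n+3\log\log n+20,\qquad T:=e^{L-1},\qquad\gamma=\frac{1}{L+1}.
\]
Then $21\leq L\leq23\log n$. Since $e^{19}>10^{4}\cdot23^{3}$, we have
\begin{equation}\label{T}
T\geq10^{4}nL^{3}.
\end{equation}
Let $\mu$ be the probability measure
\[
d\mu=\frac{c\,dt}{1+t^{2}}\quad\text{on}\ [-T,T],\qquad c:=\frac{1}{2\arctan T}\in\Big[\frac1\pi,\frac12\Big].
\]
Integrals in $t$ with no indicated domain are taken over $[-T,T]$.

The first lemma contains all the information on $f$ that we need.

\begin{lemma}\label{lemlog}
Let $0\leq h\in C^{2n}([-T,T])$ with $h(0)>0$, and let $\tau>0$ satisfy $\tau\geq T^{2n}\sup|h^{(2n)}|$. Then
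\[
\int\log(h+\tau)\,d\mu\geq\log h(0)-\frac{1}{5000L^{2}}.
\]
\end{lemma}
\begin{proof}
\textbf{Step 1:} \emph{for every $z\in\mathbb{C}$,}
\begin{equation}\label{factor}
\int\log|1-zt|\,d\mu\geq-\frac{L}{T}.
\end{equation}
We may assume $\operatorname{Im}z\geq0$. The Poisson formula in the upper half-plane gives
\[
\int_{\mathbb{R}}\frac{\log|1-zt|}{1+t^{2}}\,dt=\pi\log|1-iz|\geq\frac{\pi}{2}\log\big(1+|z|^{2}\big).
\]
For $t\geq T$ we have $\log|1-z^{2}t^{2}|\leq\log(1+|z|^{2})+2\log t$. The region $|t|>T$ therefore contributes at most $T^{-1}\log(1+|z|^{2})+2L/T$ to the last integral. Subtracting this and using $c\leq1/2$ proves \eqref{factor}.

\medskip
\textbf{Step 2.}
Let $P$ be the Taylor polynomial of $h$ at $0$ of order $2n-1$. Then $|P|\leq h+\tau$ on $[-T,T]$. Moreover, $P(t)/h(0)$ is a product of fewer than $2n$ factors $1-zt$. Hence
\[
\int\log(h+\tau)\,d\mu\geq\log h(0)-\frac{2nL}{T},
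\]
and the lemma follows from \eqref{T}.
\end{proof}

Define even functions on $[-T,T]$ by
\[
\theta(t):=\int_{|t|}^{T}\frac{ds}{1+s^{2}},\qquad\Lambda(t):=\int_{|t|}^{T}\frac{s\,ds}{1+s^{2}}.
\]
For $\phi\in C^{2}([-T,T])$, Fubini's theorem and the symmetry of $\mu$ give
\begin{align}
\int\phi\,d\mu-\phi(0)&=c\int\phi'\operatorname{sgn}(t)\,\theta\,dt=c\int\phi''\big(\Lambda-|t|\theta\big)\,dt,\label{id1}\\
\int t\phi'\,d\mu&=c\int\phi''\Lambda\,dt.\label{id2}
\end{align}

The next lemma will be applied to the second derivative of $u$ along a line. Its hypothesis prevents that derivative from being nearly constant.

\begin{lemma}\label{lemgap}
There is $\varepsilon_{0}=\varepsilon_{0}(n)>0$ with the following property. Let $b>0$ be continuous on $[-T,T]$, and suppose that
\begin{equation}\label{balance}
\int b\Lambda\,dt=(L+2)\int b|t|\theta\,dt.
\end{equation}
Put $\Phi:=c\int b(\Lambda-|t|\theta)\,dt$. Let $a:=b+\varepsilon$ with $0\leq\varepsilon\leq\varepsilon_{0}\Phi$, and put $\bar a:=\int a\,d\mu$. Then $\Phi\leq L(1+T^{2})\bar a$, and
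\begin{align}
c\int a\,\theta^{2}(1+t^{2})\,dt&\leq\frac{\Phi}{4},\label{J}\\
\log\bar a-\int\log a\,d\mu&\geq\frac{1}{3200L^{2}}.\label{gap}
\end{align}
\end{lemma}
\begin{proof}
Write $\bar b:=\int b\,d\mu$. Since $\Lambda\leq L$, we have $\Phi\leq L(1+T^{2})\bar b$, which gives the first assertion. By \eqref{balance},
\[
\Phi=c(L+1)\int b|t|\theta\,dt.
\]

\textbf{Step 1:} \emph{proof of \eqref{J}.}
From $\theta\leq\arctan(1/|t|)$ we get $|t|\theta\leq1$ and $\theta^{2}(1+t^{2})\leq\pi^{2}/4$. For $|t|\leq1$ we have $\Lambda\geq L-2$, and $\pi^{2}/4\leq3(L-2)/(L+2)$ because $L\geq21$. Treating $|t|\geq1$ and $|t|\leq1$ separately, we obtain
\[
\theta^{2}(1+t^{2})\leq2|t|\theta+\frac{3\Lambda}{L+2}.
\]
By \eqref{balance},
\[
c\int b\,\theta^{2}(1+t^{2})\,dt\leq\frac{5\Phi}{L+1}\leq\frac{5\Phi}{22}.
\]
This proves \eqref{J} if $\varepsilon_{0}$ is small.

\medskip
\textbf{Step 2:} \emph{proof of \eqref{gap}.}
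Let $\sqrt{L}\leq t\leq T$. Using $\log X\leq(1-X^{-1})(1+\log X)$ for $X\geq1$, we find
\[
\Lambda(t)\leq\log\frac{T}{t}\leq L\Big(1-\frac tT\Big),\qquad t\theta(t)\geq\frac{L}{L+1}\Big(1-\frac tT\Big).
\]
Thus $(L+2)|t|\theta-\Lambda\geq|t|\theta$ for $|t|\geq\sqrt L$, and \eqref{balance} yields
\[
\int_{|t|\geq\sqrt{L}}b|t|\theta\,dt\leq\int_{|t|\leq\sqrt{L}}b\Lambda\,dt\leq\pi L(L+1)\bar b.
\]

Let $t_{1}:=500L^{2}$ and $I:=\{t_{1}\leq|t|\leq2t_{1}\}$. By \eqref{T} we have $4t_{1}\leq T$, so $|t|\theta\geq1/4$ on $I$. Hence $\int_{I}b\,dt\leq14L^{2}\bar b$. The set $I$ has length $2t_{1}$, and the density of $\mu$ varies on it by a factor of at most $4$. Therefore, if $\varepsilon_{0}$ is small,
\[
\frac{1}{\mu(I)}\int_{I}a\,d\mu\leq0.056\,\bar b+\varepsilon\leq e^{-2}\bar a.
\]
The function $H(s):=s-1-\log s$ is convex and nonnegative, and $H\geq1$ on $(0,e^{-2}]$. By Jensen's inequality on $I$,
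\[
\log\bar a-\int\log a\,d\mu=\int H(a/\bar a)\,d\mu\geq\mu(I)\geq\frac{1}{2\pi t_{1}}\geq\frac{1}{3200L^{2}}.\qedhere
\]
\end{proof}

\section{The interior estimate}

In this section, $C$ denotes positive constants that depend only on $n$, $\delta$, and upper bounds for $\operatorname{diam}\Omega$ and $\|f\|_{C^{2n}(\overline\Omega)}$. They are independent of $\inf_{\Omega}f$.

\begin{proposition}\label{apriori}
Let $u\in C^{\infty}(\overline{\Omega})$ solve \eqref{MA} with $D^{2}u>0$, and let $\delta>0$. There is $h_{0}\geq1/C$ such that
\begin{equation}\label{second}
u(x+\xi)+u(x-\xi)-2u(x)\leq C|\xi|^{1+\gamma}
\end{equation}
whenever $u(x)\leq-2\delta$ and $|\xi|\leq h_{0}$.
\end{proposition}
\begin{proof}
Assume $0\in\Omega$, and that $U:=\{u<-\delta\}$ is not empty. Alexandrov's maximum principle \cite{Figalli} states that
\[
|u(x)|^{n}\leq C(n)(\operatorname{diam}\Omega)^{n-1}\operatorname{dist}(x,\partial\Omega)\int_{\Omega}f.
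\]
So $|u|\leq C$ and $\operatorname{dist}(U,\partial\Omega)\geq1/C$. By convexity, there is $h_{0}\in[1/C,1]$ such that the closed $Th_{0}$-neighborhood of $U$ lies in $\Omega$ and $|Du|\leq C$ on it.

Fix $\kappa=1/C$ with $4\kappa(\operatorname{diam}\Omega)^{2}\leq1$, and put $\zeta:=-u-\delta$. For $x\in\overline U$ and $0<|\xi|\leq h_{0}$, define
\[
\Phi(x,\xi):=\int u(x+t\xi)\,d\mu-u(x)>0,\qquad W:=\zeta^{2}e^{\kappa|x|^{2}}\frac{\Phi(x,\xi)}{|\xi|^{q}}.
\]
Since $u$ is smooth and $q<2$, $W$ tends to zero uniformly as $\xi\to0$. Hence it attains a positive maximum $M$ at some $(x,\xi)$ with $x\in U$. By convexity, $\Phi$ is everywhere at least $\mu([1,T])$ times the left side of \eqref{second}. It therefore suffices to prove $M\leq C$.

We assume that $M$ is large and work at the maximum point. From $\Phi\leq C|\xi|$ we get $|\xi|\leq|\xi|^{\gamma}\leq C\zeta^{2}/M$. Consequently,
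\begin{equation}\label{small}
|\xi|+\frac{|\xi|}{\zeta}+\frac{\Phi}{\zeta}\leq\frac{C}{M},\qquad\Phi\geq\frac{M}{C}|\xi|^{2}.
\end{equation}
In particular, $|\xi|<h_{0}$.

\medskip
\textbf{Step 1:} \emph{variation of the length of $\xi$.}
Let $\phi(t):=u(x+t\xi)$ and $b:=\phi''$. The derivative of $W(x,s\xi)$ vanishes at $s=1$, so $\int t\phi'\,d\mu=q\Phi$. By \eqref{id1}, \eqref{id2} and $q/\gamma=L+2$, this is exactly \eqref{balance}, and $\Phi$ is the quantity so denoted in Lemma \ref{lemgap}. Define
\[
A_{t}:=D^{2}u(x+t\xi)+\kappa\Phi\,\mathbf{I},\qquad\bar A:=\int A_{t}\,d\mu,
\]
and
\[
a(t):=A_{t}(\xi,\xi)=b(t)+\kappa\Phi|\xi|^{2}.
\]
By \eqref{small}, Lemma \ref{lemgap} applies to $a$.

\medskip
\textbf{Step 2:} \emph{variation of $x$.}
Let $g:=D_{x}\Phi$. Differentiating $\log W$ once and twice gives
\begin{equation}\label{first}
\frac{g}{\Phi}=\frac{2Du}{\zeta}-2\kappa x
\end{equation}
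and
\[
\frac{D_{x}^{2}\Phi}{\Phi}\leq\frac{g\otimes g}{\Phi^{2}}+\frac{2D^{2}u}{\zeta}+\frac{2Du\otimes Du}{\zeta^{2}}-2\kappa\mathbf{I}.
\]
By \eqref{first} and the choice of $\kappa$,
\[
\frac{2Du\otimes Du}{\zeta^{2}}\leq\frac{g\otimes g}{\Phi^{2}}+4\kappa^{2}x\otimes x\leq\frac{g\otimes g}{\Phi^{2}}+\kappa\mathbf{I}.
\]
Since $D_{x}^{2}\Phi+\kappa\Phi\mathbf{I}=\bar A-D^{2}u(x)$, we conclude that
\begin{equation}\label{Bupper}
B:=\bar A-\frac{2\,g\otimes g}{\Phi}\leq\Big(1+\frac{2\Phi}{\zeta}\Big)D^{2}u(x).
\end{equation}

\medskip
\textbf{Step 3:} \emph{a lower bound for $\det B$.}
Let $\Pi:=\{y:\bar A(\xi,y)=0\}$. Complete $\xi$ by vectors of $\Pi$ to a basis of $\mathbb{R}^{n}$ with determinant $\pm1$, and compute all determinants in this basis. The Schur complement
\[
S_{t}(y,y):=A_{t}(y,y)-\frac{A_{t}(\xi,y)^{2}}{a(t)},\quad y\in\Pi,
\]
is positive definite, and $\det A_{t}=a(t)\det S_{t}$.

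Apply the first equality in \eqref{id1} to the function $t\mapsto y\cdot Du(x+t\xi)$. Because $\operatorname{sgn}(t)\theta$ is odd, the constant term in $A_{t}$ contributes nothing, and
\[
g\cdot y=c\int A_{t}(\xi,y)\operatorname{sgn}(t)\,\theta\,dt.
\]
The Cauchy-Schwarz inequality and \eqref{J} give
\[
(g\cdot y)^{2}\leq\frac{\Phi}{4}\int\frac{A_{t}(\xi,y)^{2}}{a(t)}\,d\mu.
\]
Also $|g\cdot\xi|\leq C\Phi/M$ by \eqref{first} and \eqref{small}, while $\Phi\leq C\bar a$. Hence, for $y\in\Pi$ and $s\in\mathbb{R}$,
\begin{align*}
B(y+s\xi,y+s\xi)&\geq\bar A(y,y)-\frac{4(g\cdot y)^{2}}{\Phi}+s^{2}\Big(\bar a-\frac{4(g\cdot\xi)^{2}}{\Phi}\Big)\\
&\geq\int S_{t}(y,y)\,d\mu+s^{2}\Big(1-\frac CM\Big)\bar a.
\end{align*}
Thus $B>0$. By the concavity of $\log\det$ and \eqref{gap},
\begin{align}
\log\det B&\geq\int\log\det S_{t}\,d\mu+\log\bar a-\frac CM\nonumber\\
&\geq\int\log\det A_{t}\,d\mu+\frac{1}{3200L^{2}}-\frac CM.\label{Blower}
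\end{align}

\medskip
\textbf{Step 4.}
Put $h(t):=f(x+t\xi)$ and $\tau:=(\kappa\Phi)^{n}$. Then $\det A_{t}\geq h(t)+\tau$. We have $|h^{(2n)}|\leq C|\xi|^{2n}$, and \eqref{small} gives $\tau\geq(M/C)^{n}|\xi|^{2n}$. So Lemma \ref{lemlog} applies when $M$ is large. Combining it with \eqref{Blower}, \eqref{Bupper} and \eqref{small}, we obtain
\[
\log f(x)+\frac CM\geq\log\det B\geq\log f(x)+\frac{1}{3200L^{2}}-\frac{1}{5000L^{2}}-\frac CM.
\]
Therefore $M\leq C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Exhaust $\Omega$ by smooth uniformly convex domains $\Omega_{j}\Subset\Omega$. Let $f_{j}$ be a sufficiently fine mollification of $f$ on $\overline{\Omega_{j}}$, plus $1/j$. By Caffarelli-Nirenberg-Spruck \cite{CNS}, problem \eqref{MA} for $(\Omega_{j},f_{j})$ has a solution $u_{j}\in C^{\infty}(\overline{\Omega_{j}})$ with $D^{2}u_{j}>0$. By the stability of Alexandrov solutions \cite{Figalli}, $u_{j}\to u$ locally uniformly.

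Apply Proposition \ref{apriori} with $\delta/2$ in place of $\delta$ and pass to the limit. Then $u$ satisfies \eqref{second} on $\{u<-\delta\}$. For $x$ in this set, $p\in\partial u(x)$ and $|\xi|\leq h_{0}$, it follows that
\[
0\leq u(x+\xi)-u(x)-p\cdot\xi\leq C|\xi|^{1+\gamma}.
\]
Hence $u$ is differentiable at $x$. By convexity, every subgradient at $x+\xi$ lies within $C|\xi|^{\gamma}$ of $p$ when $|\xi|\leq h_{0}/2$. Together with the gradient bound on $\{u<-\delta\}$, this is the stated estimate. Finally, either $u\equiv0$ or these sets exhaust $\Omega$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corA}]
For (i), every point lies in a relatively compact set $\{u<l\}$ with $l$ affine, and Theorem \ref{thmA} applies to $u-l$.

For (ii), place the origin in the interior of the body. Let $H$ be the support function, extended to be homogeneous of degree one. The function $u(x):=H(x,-1)$ is an Alexandrov solution of
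\[
\det D^{2}u=\big(1+|x|^{2}\big)^{-\frac{n+2}{2}}f\bigg(\frac{(x,-1)}{\sqrt{1+|x|^{2}}}\bigg)\quad\text{in}\ \mathbb{R}^{n};
\]
see \cite{Pogorelov}. It grows at least linearly, so Theorem \ref{thmA} applies on each sublevel set. Rotating the coordinates covers the sphere.
\end{proof}

\section{Reduction to an ordinary differential equation}

From now on $\gamma\in(0,1/20]$ is rational. Choose a positive integer $\alpha$ such that $\alpha$ and $k:=q\alpha$ are both multiples of $2(n-1)$, and put
\[
w:=\frac1q,\qquad\varepsilon:=1-w,\qquad b:=1-\frac1k.
\]
Then $0<\varepsilon\leq1/20$ and $w\leq b<1$.

Let $P\geq0$ be an even polynomial of degree $D\leq n-2$ with $P(0)>0$. With $r:=|x'|$, define
\begin{equation}\label{f}
f(x):=k^{n}r^{\beta}P\big(x_{1}r^{-\alpha}\big),\qquad\beta:=nk-2\alpha-2(n-1).
\end{equation}
We have $\beta-\alpha D\geq n(k-\alpha)-2(n-1)\geq0$. Hence $\beta-\alpha D=2j(n-1)$ for an integer $j\geq0$, and $f$ is a nonnegative polynomial in $x_{1}$ and $r^{2}$.

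We look for a solution of the form
\[
u=r^{k}\phi(y),\qquad y:=x_{1}r^{-\alpha},
\]
with $\phi$ even. Put $z:=\phi'$ and $\psi:=\phi-wyz$. Then $\psi'=\varepsilon z-wyz'$, and
\begin{gather*}
u_{r}=kr^{k-1}\psi,\qquad u_{11}=r^{k-2\alpha}z',\\
u_{1r}=kr^{k-\alpha-1}\psi',\qquad u_{rr}=k^{2}r^{k-2}(b\psi-wy\psi').
\end{gather*}
Since $\det D^{2}u=(u_{r}/r)^{n-2}(u_{11}u_{rr}-u_{1r}^{2})$, the equation $\det D^{2}u=f$ for $r>0$ becomes
\begin{equation}\label{ode}
(b\psi+\varepsilon wyz)\,z'=\varepsilon^{2}z^{2}+P\psi^{2-n}.
\end{equation}

For $\lambda>0$ we solve \eqref{ode} with $\phi(0)=\lambda^{1/n}$ and $\phi'(0)=0$. Let $[0,Y(\lambda))$ be the maximal interval on which the solution exists and $\psi>0$. On this interval $z'>0$ and $z\geq0$. In terms of
\[
v:=\frac{z}{\psi},\qquad E:=\psi^{n},\qquad d:=b+\varepsilon wyv,
\]
the problem reads $v(0)=0$, $E(0)=\lambda$, and
\begin{equation}\label{sys}
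v'=\frac{(1+wyv)P/E-\varepsilon(b-\varepsilon)v^{2}}{d},\qquad E'=\frac{n(\varepsilon bvE-wyP)}{d}.
\end{equation}
The bounds $b\leq d\leq\min\{1+wyv,\ b(1+\varepsilon yv)\}$ and $d\geq\varepsilon wyv$ imply
\begin{equation}\label{ineq}
v'\geq\frac PE-\varepsilon v^{2},\qquad\frac{n\varepsilon v}{1+\varepsilon yv}E-nyP\leq E'\leq\frac{nq}{y}E.
\end{equation}

\begin{lemma}\label{lemode}
$(\mathrm{i})$ If $Y(\lambda)<\infty$, then $E(y)\to0$ as $y\to Y(\lambda)$.

$(\mathrm{ii})$ $Y(\lambda)\leq1$ for all sufficiently small $\lambda$.

$(\mathrm{iii})$ For each $m\geq1$, the value $E(m)$, defined as $0$ when $Y(\lambda)\leq m$, is a continuous function of $\lambda$ that takes every positive value.

$(\mathrm{iv})$ The set $\mathcal{T}:=\{\lambda:Y(\lambda)=\infty\}$ has a least element if it is not empty.
\end{lemma}
\begin{proof}
\textbf{Step 1:} \emph{proof of $(\mathrm{i})$.}
By \eqref{ineq}, $Ey^{-nq}$ is nonincreasing, so $E$ has a finite limit at $Y(\lambda)$. If this limit were positive, \eqref{sys} would give $v'\leq C(1+v)$, and the solution could be continued.

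\medskip
\textbf{Step 2:} \emph{proof of $(\mathrm{ii})$.}
Choose $y_{0}\in(0,1]$ and $p>0$ with $p\leq P\leq2p$ on $[0,y_{0}]$, and suppose $Y(\lambda)>y_{0}$. By \eqref{sys}, the function $R:=vE\geq0$ satisfies
\[
d\,R'=P+v\big[\varepsilon\big((n-1)b+\varepsilon\big)R-(n-1)wyP\big].
\]
As long as $R\leq3py$, the bracket is at most $(0.15n-0.95(n-1))yP\leq-yP$. Then
\begin{equation}\label{R}
d\,R'\leq(1-yv)P,
\end{equation}
and in particular $R'<3p$. Since $R(0)=0$ and $R'(0)<3p$, both $R\leq3py$ and \eqref{R} hold on all of $[0,y_{0}]$. On this interval $E'\leq0$ by \eqref{sys}, so $v=z/\psi$ is increasing.

If $yv\geq2$ throughout $[y_{0}/10,y_{0}]$, then $d\leq2(yv-1)$ there, and \eqref{R} gives $R'\leq-p/2$. This would imply $R(y_{0})\leq(0.3-0.45)py_{0}<0$, which is impossible. Hence $v\leq20/y_{0}$ on $[0,y_{0}/10]$. Integrating $v'\geq p/\lambda-v^{2}$ over this interval yields $\lambda\geq py_{0}^{2}/600$.

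\medskip
\textbf{Step 3:} \emph{proof of $(\mathrm{iii})$ and $(\mathrm{iv})$.}
Let $\lambda_{i}\to\lambda>0$, where $Y:=Y(\lambda)<\infty$, and mark the corresponding solutions with the index $i$. For $y_{1}<Y\leq y<Y(\lambda_{i})$ we have
\[
E_{i}(y)\leq E_{i}(y_{1})(y/y_{1})^{nq}.
\]
By (i) and continuous dependence on initial data, $E_{i}\to0$ uniformly on $[Y,Y']\cap[0,Y(\lambda_{i}))$ for each $Y'>Y$. This proves the continuity in (iii) at those $\lambda$ for which $Y(\lambda)\leq m$. At the other $\lambda$ it follows from continuous dependence. The function in (iii) vanishes for small $\lambda$ by (ii). For large $\lambda$ it is at least $\lambda-n\int_{0}^{m}yP\,dy$, by \eqref{ineq} and (i). This proves (iii).

Suppose now that all $\lambda_{i}$ belong to $\mathcal{T}$. Then $\psi_{i}\to0$ uniformly on $[Y,2Y]$. The functions $\phi_{i}y^{-q}$ decrease because $\psi_{i}>0$, and $wyz_{i}\leq\phi_{i}$. Hence $z_{i}$ is uniformly bounded on $[Y,2Y]$. But then \eqref{ode} gives $\int_{Y}^{2Y}z_{i}'\,dy\to\infty$, a contradiction. So $\mathcal{T}$ is closed in $(0,\infty)$, and (iv) follows from (ii).
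\end{proof}

\begin{proposition}\label{reduction}
If $\mathcal{T}$ is not empty, then the conclusion of Theorem \ref{thmB} holds with the polynomial \eqref{f}.
\end{proposition}
\begin{proof}
Take the solution with $\lambda=\min\mathcal{T}$ and extend it evenly. The resulting function $u$ is positive and smooth for $r>0$, and solves the equation there.

\medskip
\textbf{Step 1:} \emph{convexity and growth.}
As a function of $(x_{1},r)$ on the half-plane $r>0$, $u$ satisfies $u_{11}>0$, $u_{11}u_{rr}-u_{1r}^{2}\geq0$ and $u_{r}>0$. Therefore the functions $u(x_{1},|x'|+s)$, $s>0$, are convex on $\mathbb{R}^{n}$. Their decreasing limit as $s\to0$ extends $u$ to a finite convex function on $\mathbb{R}^{n}$.

Put $\nu:=1/\alpha$ and $\chi(\rho):=\rho^{k}\phi(\rho^{-\alpha})$. Then
\[
u=|x_{1}|^{q}\chi\big(r|x_{1}|^{-\nu}\big)\quad\text{for}\ x_{1}\neq0.
\]
The function $\chi$ is convex and increasing, so it extends to a $C^{1}$ function on $[0,\infty)$. If $\chi(0)=0$, then $u$ vanishes on the $x_{1}$-axis. By convexity it is then constant on all parallel lines, which contradicts $u_{11}>0$. Thus $c_{0}:=\chi(0)>0$. It follows that $u>0=u(0)$ away from the origin, and so $u\to\infty$ at infinity.

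\medskip
\textbf{Step 2:} \emph{$\chi'(0)=0$.}
On the hyperplane $x_{1}=1$ we have $f=\rho^{2j(n-1)}F(\rho^{2})$, where $\rho=r$ and $F$ is a polynomial with $F(0)>0$. Put $J:=(n-1)(2j+1)$. In terms of $\chi$, the equation $\det D^{2}u=f$ reads
\begin{equation}\label{chi}
\big[q\gamma\chi+\nu(1-\nu)\rho\chi'\big]\chi''=(q-\nu)^{2}(\chi')^{2}+\rho^{J-1}F(\rho^{2})(\chi')^{2-n}.
\end{equation}
If $\chi'(0)>0$, this equation is regular along the whole trajectory over $0\leq\rho\leq1$. The data at $\rho=1$, that is at $y=1$, depend continuously on $\lambda$. So for all nearby $\lambda$ the solution of \eqref{chi} exists on $[0,1]$ with $\chi'>0$. This means that $\phi$ exists on $[1,\infty)$ with $\psi>0$, contradicting the minimality of $\lambda$.

\medskip
\textbf{Step 3:} \emph{smoothness on the axis.}
We may read \eqref{chi} as a linear first-order equation for $\Xi:=(\chi')^{n-1}$, with continuous coefficients on $[0,1]$ and $\Xi(0)=0$. It shows that $\Xi/\rho^{J}$ has a positive limit at $0$. Hence $\chi'=\rho^{2j+1}h$, with $h$ continuous and positive on $[0,1]$. Regard $\chi$, $h$ and $H:=h^{n-1}$ as functions of $s=\rho^{2}$. Then
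\[
2\chi_{s}=s^{j}h,\qquad2sH_{s}+JH=(n-1)\frac{F(s)+(q-\nu)^{2}s^{j+1}h^{n}}{q\gamma\chi+\nu(1-\nu)s^{j+1}h}.
\]
Suppose $h\in C^{i}([0,1])$. Then $\chi\in C^{i+1}$, and the last right-hand side has the form $JH(0)+sG(s)$ with $G\in C^{i}$. Consequently,
\[
H(s)=H(0)+\frac s2\int_{0}^{1}t^{J/2}G(ts)\,dt,\qquad2H_{s}=G(s)-\frac J2\int_{0}^{1}t^{J/2}G(ts)\,dt.
\]
So $h\in C^{i+1}([0,1])$. By induction, $\chi$ is a smooth function of $\rho^{2}$.

Thus $u$ is a smooth solution in $\mathbb{R}^{n}\setminus\{0\}$. All its partial derivatives vanish at the origin, so $\partial u(0)=\{0\}$. Hence $u$ is an Alexandrov solution in $\mathbb{R}^{n}$.
\end{proof}

\section{Construction of the polynomial}

In this section $n$ is large, and $C$ and $C_{0}$ denote absolute constants. Put
\[
\ell:=\log n,\qquad m:=\ell^{2},\qquad N:=\Big\lfloor\frac{n}{\ell^{3}}\Big\rfloor,\qquad\sigma:=\frac{\pi}{2(\ell-6\log\ell)}.
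\]
Let $d\omega$ be the normalized area measure on $\mathbb{S}^{2}$, and define
\begin{equation}\label{K}
K(y):=\int_{\mathbb{S}^{2}}e^{m\omega_{1}}\cos(y\omega_{2})\,d\omega=\frac{\sinh\sqrt{m^{2}-y^{2}}}{\sqrt{m^{2}-y^{2}}}.
\end{equation}
The identity follows by analytic continuation from $\int e^{\xi\cdot\omega}d\omega=\sinh|\xi|/|\xi|$. Note that $1\leq K\leq e^{m}$ on $[-m,m]$, and $|K|\leq1$ on the rest of the real line.

\begin{lemma}\label{lemQ}
There is a real even polynomial $Q$ of degree at most $N$ such that
\begin{align}
|Q-K|&\leq e^{-m}K&&\text{on}\ [0,m],\label{Q1}\\
|Q(y)|&\leq2e^{\sigma(y-m)}&&\text{on}\ [m,n],\label{Q2}\\
|Q(y)|&\leq2e^{\sigma(n-m)}(2y/n)^{N}&&\text{on}\ [n,\infty).\label{Q3}
\end{align}
\end{lemma}
\begin{proof}
The function $t(\zeta):=\frac{2\sigma}{\pi}\log\frac{1+\zeta}{1-\zeta}$ maps the unit disc onto the strip $|\operatorname{Im}t|<\sigma$. Its inverse is $\zeta(t)=\tanh(\pi t/(4\sigma))$. Expand
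\[
\cos\big(y\,t(\zeta)\big)=\sum_{i\geq0}p_{i}(y)\zeta^{i}.
\]
Since $t(0)=0$, each $p_{i}$ is a real even polynomial of degree at most $i$. Cauchy's estimate gives $|p_{i}(y)|\leq e^{\sigma|y|}$ for real $y$.

Let $X:=e^{\pi/(2\sigma)}=n/\ell^{6}$. For $t\in[-1,1]$ we have $|\zeta(t)|\leq1-1/X$, and hence
\[
\sum_{i>N}|\zeta(t)|^{i}\leq Xe^{-(N+1)/X}\leq ne^{-\ell^{3}}\leq e^{-3m}.
\]
Define $Q$ by replacing $\cos(y\omega_{2})$ in \eqref{K} with $\sum_{i\leq N}p_{i}(y)\zeta(\omega_{2})^{i}$. Then
\[
|Q(y)-K(y)|\leq e^{-2m}e^{\sigma|y|},\quad\forall y\in\mathbb{R}.
\]
As $\sigma\leq1$, this gives \eqref{Q1} and \eqref{Q2}. It follows that $|Q|\leq2e^{\sigma(n-m)}$ on $[-n,n]$. Finally, by Chebyshev's inequality, a polynomial of degree at most $N$ that is bounded by $1$ on $[-1,1]$ is bounded by $(2x)^{N}$ for $x\geq1$. This gives \eqref{Q3}.
\end{proof}

We take $P:=Q^{2}$. It is even and nonnegative, $P(0)>0$, and its degree is at most $2N\leq n-2$. So Section 4 applies. Define
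\[
\mathcal{E}(y):=n^{3}+\int_{y}^{m}tP(t)\,dt,\quad0\leq y\leq m.
\]

\begin{lemma}\label{lemZ}
There is an absolute constant $C_{0}$ such that
\[
\int_{0}^{m}\frac{P}{\mathcal{E}}\,dy\geq Z:=\pi\Big(1-\frac{C_{0}}{\ell}\Big).
\]
\end{lemma}
\begin{proof}
Put $s:=\sqrt{m^{2}-y^{2}}$ and $g(s):=s^{-1}\sinh^{2}s$. Then
\[
K^{2}(y)=\frac{g(s)}{s},\qquad\int_{y}^{m}tK^{2}(t)\,dt=\int_{0}^{s}g.
\]
The function $g$ is increasing, and $g'/g\geq2-2/s$ on $[s/2,s]$. For $s\geq2$ it follows that
\[
\int_{0}^{s}g\leq\frac{g(s)}{2-2/s}+\frac s2\,e^{1-s}g(s)\leq\frac{g(s)}{2}\Big(1+\frac Cs\Big).
\]
For $s\geq2\ell$ we also have $n^{3}\leq g(s)/s$. By \eqref{Q1},
\[
\frac{P}{\mathcal{E}}\geq\frac2s\Big(1-\frac C\ell\Big)\quad\text{where}\ s\geq2\ell.
\]
The integral of $2/s$ with respect to $y$ over this range equals $2\arccos(2/\ell)$, which is at least $\pi-C/\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
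By Lemma \ref{lemode}(iii), there is $\lambda$ with $Y(\lambda)>m$ and $E(m)=n^{4}$. In view of Proposition \ref{reduction}, it suffices to prove that $Y(\lambda)=\infty$.

\medskip
\textbf{Step 1:} \emph{a lower bound for $v$.}
By \eqref{ineq} we have $E'\geq-nyP$, so $E\leq n\mathcal{E}$ on $[0,m]$. Define
\[
V(y):=\frac1n\int_{0}^{\min\{y,m\}}\frac{P}{\mathcal{E}},\qquad\underline{v}:=\frac{V}{1+\varepsilon yV}.
\]
For $y\neq m$,
\[
v'\geq V'-\varepsilon v^{2},\qquad\underline{v}'=\frac{V'-\varepsilon V^{2}}{(1+\varepsilon yV)^{2}}\leq V'-\varepsilon\underline{v}^{2}.
\]
Both $v$ and $\underline v$ vanish at $0$, so $v\geq\underline{v}$. Lemma \ref{lemZ} now gives $1/v\leq n/Z+\varepsilon y$ for $y\geq m$. Inserting this in \eqref{ineq}, we obtain on $[m,Y(\lambda))$
\begin{equation}\label{growth}
E'\geq\vartheta E-nyP,\qquad\vartheta(y):=\Big(\frac{1}{\varepsilon Z}+\frac{2y}{n}\Big)^{-1}.
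\end{equation}

\medskip
\textbf{Step 2:} \emph{comparison with the growth of $P$.}
By \eqref{range}, $1/\varepsilon=1+1/\gamma\leq\ell-7\log\ell+1$. Hence, for large $n$,
\[
\frac{\pi}{\vartheta(n)}\leq\ell-7\log\ell+C\leq\ell-6\log\ell-1,
\]
and therefore
\begin{equation}\label{rate}
\vartheta(n)\geq2\sigma+\frac{\pi}{\ell^{2}}.
\end{equation}
Let $\mathcal{G}(y):=\exp\int_{m}^{y}\vartheta$. Since $\vartheta$ is decreasing, \eqref{Q2} and \eqref{rate} give $P/\mathcal{G}\leq4$ on $[m,n]$.

The function $y\vartheta(y)$ is increasing, and $n\vartheta(n)\geq\pi n/\ell^{2}\geq2N+3$. Thus $\mathcal{G}(y)\geq\mathcal{G}(n)(y/n)^{2N+3}$ for $y\geq n$. By \eqref{Q3} and \eqref{rate},
\[
\frac{P}{\mathcal{G}}\leq4\cdot4^{N}e^{-\pi(n-m)/\ell^{2}}\Big(\frac ny\Big)^{3}\leq4\Big(\frac ny\Big)^{3}\quad\text{on}\ [n,\infty).
\]
Consequently,
\[
\int_{m}^{\infty}\frac{yP}{\mathcal{G}}\,dy\leq6n^{2}.
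\]

\medskip
\textbf{Step 3.}
Inequality \eqref{growth} says that $(E/\mathcal{G})'\geq-nyP/\mathcal{G}$. Integrating from $m$ gives
\[
E\geq\frac{E}{\mathcal{G}}\geq n^{4}-6n^{3}>0\quad\text{on}\ [m,Y(\lambda)).
\]
By Lemma \ref{lemode}(i), $Y(\lambda)=\infty$. This proves Theorem \ref{thmB}.
\end{proof}

\end{document}
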